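\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newenvironment{pf}{\emph{Proof. }}{\qed\smallskip}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Bdr}{B_{\mathrm{dR}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\hgt}{\operatorname{ht}}
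\newcommand{\val}{\operatorname{val}}

\begin{document}

\title{Motivic zeta-functions and Hodge level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motivic zeta-function of a smooth complex projective
variety is irrational whenever $h^{a,b}\neq 0$ for some $a,b$ with
$|a-b|\geq 2$. This holds even after the affine line is inverted and the
Grothendieck ring is completed. The bound $2$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The completed Grothendieck ring}
Let $K_0[\cV_\bbC]$ be the Grothendieck ring of complex varieties and put
$\bbL=[\bbA^1]$. Let $F_n\subset K_0[\cV_\bbC][\bbL^{-1}]$ be the subgroup
spanned by the classes $[Z]\bbL^{-j}$ with $\dim Z-j\leq n$. The completion
$$\hK=\varprojlim_{n\to-\infty}K_0[\cV_\bbC][\bbL^{-1}]/F_n$$
is the ring in which motivic integrals take their values. A {\it motivic
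measure} is a ring homomorphism defined on $K_0[\cV_\bbC]$.

\subsection{Rationality of the zeta-function}
Write $X^{(n)}=X^n/S_n$. Kapranov's zeta-function \cite{Ka} is
$$\zeta(X,t)=\sum_{n\geq 0}[X^{(n)}]t^n,$$
and $\zeta_\mu(X,t)$ is its image under a measure $\mu$. As in \cite{LL3}, a
power series $f$ over a commutative ring is {\it rational} if $Bf$ is a
polynomial for some polynomial $B$ with $B(0)=1$. Ring homomorphisms preserve
this property. Thus irrationality over $\hK$ implies irrationality over
$K_0[\cV_\bbC]$, over $K_0[\cV_\bbC][\bbL^{-1}]$, and over the Grothendieck
ring of stacks \cite{Ek}.

Curves have rational zeta-functions \cite{Ka}. Larsen and Lunts \cite{LL1}
found a measure $\mu$ with values in a field such that $\zeta_\mu(X,t)$ is
irrational for all surfaces with $h^{2,0}\geq 2$. In \cite{LL2} they proved
irrationality for all surfaces of nonnegative Kodaira dimension. Shein
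\cite{Sh} extended this to varieties of dimension at least two which have
nonnegative Kodaira dimension or a nonzero holomorphic form of positive even
degree; see also Burke \cite{Bu}. Ershov \cite{Er} gave unirational and Fano
examples using unramified cohomology. These results say nothing once $\bbL$
is inverted, and Denef and Loeser \cite[Conjecture 7.5.1]{DL} conjectured
that rationality holds in the localized ring. Over $\bbQ$ the conjecture was
disproved in \cite{LL3} by a K3 surface with large Galois image. That argument
does not apply over $\bbC$.

Our main result replaces the condition on $h^{2,0}$ by a condition on
arbitrary Hodge numbers, and it holds in the completed ring.

\begin{thm}\label{main}
Let $X$ be a smooth connected complex projective variety. Assume that
$h^{a,b}(X)\neq 0$ for some $a,b$ with $|a-b|\geq 2$. Then $\zeta(X,t)$ is not
rational over $\hK$.
\end{thm}

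No other pair $(a,b)$ can be allowed. Indeed, if $D$ is a smooth projective
curve of positive genus, then $D\times\bbP^{d-1}$ has $h^{a,b}\neq 0$ for all
$0\leq a,b\leq d$ with $|a-b|\leq 1$, and its zeta-function
$\prod_{j<d}\zeta(D,\bbL^jt)$ is rational.

The theorem does not require any holomorphic forms, and it applies to many
rationally connected varieties. For a smooth hypersurface of degree $k\geq 3$
and dimension $d$, the largest value of $|a-b|$ is
$d-2\lfloor (d+1)/k\rfloor$. This gives the following.

\begin{cor}
Let $X$ be a smooth complex projective hypersurface of degree at least $3$ and
dimension at least $2$. Unless $X$ is a cubic of dimension $2$, $3$ or $5$, or
a quartic threefold, $\zeta(X,t)$ is not rational over $\hK$.
\end{cor}

The proof of Theorem \ref{main} does not produce a measure with values in a
field. For surfaces we construct one separately, and obtain a statement which
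contains the theorem of \cite{LL1} in its original form.

\begin{thm}\label{field}
There are a field $\cH$ and a ring homomorphism $\mu:\hK\to\cH$ such that
$\zeta_\mu(X,t)$ is irrational for every smooth connected complex projective
surface $X$ with $h^{2,0}(X)\geq 1$.
\end{thm}

We do not decide which varieties with all Hodge numbers in the range
$|a-b|\leq 1$ have rational zeta-function. Over $K_0[\cV_\bbC]$ this is not
determined by the Hodge numbers, as one sees by applying \cite{LL2} to
Enriques surfaces and rational surfaces.

\subsection{The $p$-th symmetric product}
Let $p$ be a large prime. With $p$-adic coefficients, $\zeta(X,t)$ agrees
modulo $t^p$ with a rational function whose degree does not depend on $p$. If
$\zeta(X,t)$ is rational, the two must therefore agree in degree $p$ as well.
This idea is due to \cite{LL3}. In Section 2 we apply it to a category of
motives, and conclude that a certain summand of the motive of a resolution of
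$X^p/(\bbZ/p)$ comes from powers of $X$.

Section 4 shows that this is impossible. When $a+b$ is even, the obstruction
is an intersection number equal to $1/p$. When $a+b$ is odd, it is a torsion
class obtained from Steenrod's external power. We show that this class cannot
be reached by the algebraic cycles in question, using the integral $p$-adic
Hodge theory of Bhatt, Morrow and Scholze \cite{BMS}. The necessary estimates
are in Section 3. Their model is the study of the supports of mod $p$ classes
by reduction modulo $p$, due to Bloch and Esnault \cite{BE} and, in prismatic
form, to Farb, Kisin and Wolfson \cite{FKW}.

Theorem \ref{field} is proved in Section 5, independently of the rest.
Measures built from integral Hodge structures were used earlier by Ekedahl
\cite{Ek} and Efimov \cite{Ef}.

\section{Symmetric products and motives with $p$-adic coefficients}

\subsection{The choice of $p$}\label{prime}
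In Sections 2--4, $X$ is a smooth connected projective variety of dimension
$d\geq 2$, and $b(X)$ is the sum of its Betti numbers. Choose a finitely
generated subring $R\subset\bbC$ over which $X$ has a smooth projective model
with free de Rham cohomology. Enlarge $R$ so that it contains the matrix
entries of the projectors onto the spaces $H^{a,b}(X)$ in an integral basis.

By Cassels' embedding theorem \cite{Ca}, $R$ embeds in $\bbZ_p$ for infinitely
many $p$. Take such a prime $p>\max(d+1,b(X))$ for which $H^*(X,\bbZ)$ has no
$p$-torsion. Extend the embedding to an isomorphism
$\bbC\simeq\overline{\bbQ}_p$, and identify these two fields. Then:

\medskip

(i) $X$ has a smooth projective model over $\bbZ_p$ whose special fibre has
torsion-free crystalline cohomology;

(ii) for every $m$, the subgroup $H^*(X^m,\bbZ_p)\subset H^*(X^m,\bbC)$ is the
direct sum of its intersections with the spaces $H^{a,b}(X^m)$.

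\medskip

\noindent We identify singular and \'etale cohomology, and trivialize Tate
twists by the roots of unity $e^{2\pi i/p^r}$.

\subsection{The category $\cM$}
Let $\pi_i\in H^{2d}(X^2,\bbZ_p)$ be the K\"unneth components of the diagonal.
They are not known to be algebraic, so we adjoin them in the manner of
\cite{An}. For $Z$ smooth and projective, call a class in $H^*(Z,\bbZ_p)$
{\it admissible} if it is a $\bbZ_p$-linear combination of classes
$$\gamma_*(\pi_{i_1}\times\cdots\times\pi_{i_m}),$$
where $m\geq 0$ and $\gamma$ is an algebraic cycle on $X^{2m}\times Z$.
Admissible classes are stable under pullback, pushforward and products. Hence
admissible correspondences can be composed. They preserve the difference $a-b$
of Hodge types. Up to the appropriate Tate twist, each of them commutes with
an open subgroup of $\operatorname{Gal}(\overline{\bbQ}_p/\bbQ_p)$.

Let $\cM$ be the idempotent complete tensor category of covariant pure motives
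whose morphisms are admissible correspondences. Torsion classes are not
discarded. We write $M(Z)$ for the motive of $Z$ and $\{j\}$ for the twist by
the $j$-th power of the Lefschetz motive. The groups of morphisms are finitely
generated over $\bbZ_p$, so the Krull--Schmidt theorem holds. The Grothendieck
ring $K_0(\cM)$, taken with respect to direct sums, is therefore free on the
classes of indecomposable objects.

Let $\langle X\rangle$ consist of the direct summands of finite sums of objects
$M(X^m)\{j\}$. Their classes span a subring $K_X\subset K_0(\cM)$. By
Krull--Schmidt, an object whose class lies in $K_X$ belongs to
$\langle X\rangle$.

A nonzero object has nonzero homology mod $p$. Indeed, suppose that an
idempotent $e$ kills $H^*(Z,\bbF_p)$. Then $1\otimes e$ kills
$H^*(Z\times Z,\bbF_p)$, and hence $H^*(Z\times Z,\bbZ_p)$ by Nakayama's lemma.
Applying it to the diagonal gives $e=0$. Now filter $K_0(\cM)$ by the spans of
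the objects whose mod $p$ homology vanishes in degrees $>2n$. This filtration
is multiplicative, exhaustive and separated. So $K_0(\cM)$ is a subring of its
completion $\hK(\cM)$.

\subsection{Motives of quotients}\label{quot}
We need a few facts about Voevodsky's category $DM$ of geometric motives over
$\bbC$ with coefficients in $\bbZ_{(p)}$.

\medskip

\noindent A. The category $DM$ contains Chow motives as a full subcategory,
and motives with compact support define a measure $K_0[\cV_\bbC]\to K_0(DM)$
\cite{Vo}. The group $K_0(DM)$ equals the Grothendieck group of Chow motives
\cite{Bo}. We obtain a measure $\nu:K_0[\cV_\bbC]\to K_0(\cM)$. The class of an
$n$-dimensional variety is a combination of smooth projective varieties of
dimension $\leq n$, so $\nu$ extends to a homomorphism $\hK\to\hK(\cM)$.

\medskip

\noindent B. For subgroups $H\subset G\subset S_n$, the projection
$f:M(X^n/H)\to M(X^n/G)$ has a transfer $f^t$ (see \cite{SV}). It is given by
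the natural morphism from $X^n/G$ to the $[G:H]$-th symmetric product of
$X^n/H$. We have
$$ff^t=[G:H],\qquad f^tf=\sum_{g\in H\backslash G/H}T_g,$$
where $T_1$ is the identity and $T_g$ factors through
$M(X^n/(H\cap gHg^{-1}))$. If $H$ is normal, then $T_g$ is the action of $g$.
If in addition $[G:H]$ is prime to $p$, it follows that
$M(X^n/G)=M(X^n/H)^{G/H}$.

\begin{lemma}\label{recurrence}
Suppose that $B\,\zeta(X,t)=A$ with $A,B\in\hK[t]$ and $B(0)=1$. If
$p>\deg A+\deg B+b(X)$, then $\nu[X^{(p)}]\in K_X$.
\end{lemma}

\begin{pf}
The projectors $\pi_i$ split $M(X)$ into its even and odd parts $M^+$ and
$M^-$. Put
$$P=\sum_{j<p}[\Sym^jM^-]t^j,\qquad Q=\sum_{j<p}(-1)^j[\wedge^jM^+]t^j.$$
These polynomials have coefficients in $K_X$. Looking at mod $p$ homology, we
see that their degrees are at most $b(X)$. By \ref{quot}.B,
$\nu[X^{(n)}]=[\Sym^nM(X)]$ for $n<p$. For $0<n<p$ we also have
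$\sum_j(-1)^j[\wedge^jM^+][\Sym^{n-j}M^+]=0$, because the corresponding
identity holds for projective $\bbZ_p[S_n]$-modules. Therefore
$$Q\,\zeta_\nu(X,t)\equiv P\pmod{t^p}.$$
The polynomial $Q\nu(A)-P\nu(B)$ is then divisible by $t^p$ and has degree less
than $p$, so it is zero. Since $\nu(B)$ is an invertible power series,
$Q\,\zeta_\nu(X,t)=P$ over $\hK(\cM)$, and hence over $K_0(\cM)$. Now compare
the coefficients of $t^p$.
\end{pf}

\subsection{The cyclic product}
Let $C\subset S_p$ be generated by a $p$-cycle, let $N$ be its normalizer, and
put $\Gamma=N/C=\bbF_p^\times$. The group $C$ acts freely on $X^p$ away from
the small diagonal $\Delta\simeq X$. Put
$$S=X^p/C,\qquad U=S-\Delta.$$
Let $\rho:Y\to S$ be the functorial resolution \cite[Theorem 3.36]{Ko}. This
resolution is projective, is an isomorphism over the smooth locus, and commutes
with smooth morphisms. Actions of algebraic groups lift to it
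\cite[3.9.1]{Ko}. In particular, $\Gamma$ acts on $Y$. Let $E=Y-U$.

\begin{lemma}\label{exceptional}
{\rm (i)} In $DM$, the motive $M(E)$ is a finite sum of motives $M(X)\{j\}$.

{\rm (ii)} The kernel of $H^*(Y,\bbZ_p)\to H^*(U,\bbZ_p)$ is spanned by images
of $H^*(X,\bbZ_p)$ under algebraic correspondences.

{\rm (iii)} For every equivariant class $\theta\in H^*_C(X^p,\bbZ_p)$, the
restriction $\theta|_U$ extends to a class in $H^*(Y,\bbZ_p)$.
\end{lemma}

\begin{pf}
Write $(\bbC^d)^p=\bbC^d\oplus V$ as a representation of $C$, with $V^C=0$.
Let $W\to V/C$ be the functorial resolution and $F$ its fibre over the origin.
If $X_0\subset X$ is open and \'etale over $\bbA^d$, then
$X_0^p/C\to\bbA^d\times V/C$ is \'etale along the diagonal. So a neighbourhood
of $E|_{X_0}$ in $Y$ is \'etale over $\bbA^d\times W$, and
$E|_{X_0}\simeq X_0\times F$.

The torus of diagonal matrices in an eigenbasis of $V$ acts on $W$, so $W$ is a
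smooth toric variety. Take a general one-parameter subgroup with positive
weights on $V$. Its attracting cells pave $W$ by affine spaces, and its
repelling cells pave $F$. Thus $M(F)$ is a sum of motives $\bbZ_{(p)}\{j\}$.
Since the action contracts $V/C$ to the origin, we have
$$H^*(F,\bbZ)=H^*(W,\bbZ)=CH^*(W).$$
As $W$ is smooth and toric, this ring is generated by $\operatorname{Pic}W$.

The group $\operatorname{Pic}W$ is generated by the divisors contained in $F$
and by the reflexive pullbacks of the sheaves of semi-invariants of $C$. All of
these have counterparts on $Y$ with the same restriction to a fibre over $X_0$.
For a divisor $F'\subset F$ take the closure of $X_0\times F'$, and for a
character of $C$ take the reflexive pullback of the corresponding sheaf on $S$.
So there are homogeneous classes in $CH^*(Y)$ which restrict to a basis of the
cohomology of one fibre of $E\to X$. By local triviality they do so on every
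fibre. They define a morphism $M(E)\to\bigoplus M(X)\{j\}$. Over any open set on
which $E$ is trivial, the corresponding morphism is block triangular with
invertible diagonal blocks. Assertion (i) follows by Mayer--Vietoris.

Now consider the exact sequence, with coefficients in $\bbZ_p$,
$$H_{2pd-i}(E)\to H^i(Y)\to H^i(U)\to H_{2pd-i-1}(E).$$
The composites $M(X)\{j\}\to M(E)\to M(Y)$ are algebraic correspondences, which
proves (ii). By (i), the last group is torsion-free. So (iii) can be checked
with coefficients in $\bbQ_p$. There it holds because
$H^*_C(X^p,\bbQ_p)=H^*(S,\bbQ_p)$.
\end{pf}

The following proposition is the only consequence of rationality that we use.

\begin{prop}\label{factor}
Under the hypotheses of Lemma \ref{recurrence}, there are finitely many
homogeneous admissible correspondences $\alpha_r$ from $Y$ to $X^{m_r}$, and
algebraic correspondences $\beta_r$ of the opposite degrees from $X^{m_r}$ to
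$Y$, such that
\begin{equation}\label{factoreq}
y=\sum_r\beta_r(\alpha_r(y))\quad\text{for all }y\in H^*(Y,\bbZ_p)^\Gamma.
\end{equation}
\end{prop}

\begin{pf}
Apply \ref{quot}.B to $N\subset S_p$. The index is prime to $p$, so
$$M(X^p/N)=M(X^{(p)})\oplus M',$$
where $f$ vanishes on $M'$. The identity of $M'$ is then induced by
$-\sum_{g\notin N}T_g$. For $g\notin N$ the order of $N\cap gNg^{-1}$ is prime
to $p$, so $T_g$ factors through $M(X^p)$. Hence $M'$ is a summand of a sum of
copies of $M(X^p)$.

Next take $\Gamma$-invariants in the blowup triangle
$$M(E)\to M(Y)\oplus M(\Delta)\to M(S).$$
We have $M(S)^\Gamma=M(X^p/N)$. Together with Lemma \ref{exceptional}(i), this
gives
$$[M(Y)^\Gamma]\equiv\nu[X^p/N]\equiv\nu[X^{(p)}]\pmod{K_X}.$$
By Lemma \ref{recurrence}, $M(Y)^\Gamma$ belongs to $\langle X\rangle$. This
yields (\ref{factoreq}) with $\alpha_r$ and $\beta_r$ admissible. Each
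$\beta_r$ is a combination of maps
$z\mapsto\gamma_*(z\times\pi_{i_1}\times\cdots\times\pi_{i_m})$ with $\gamma$
algebraic. Absorbing the coefficients and the classes $\pi_i$ into the
$\alpha_r$, we make the $\beta_r$ algebraic.
\end{pf}

\section{Heights of cohomology classes}

\subsection{Integral $p$-adic Hodge theory}\label{bms}
Let $\cO$ be the ring of integers of $\bbC_p$. Its tilt $\cO^\flat$ is a
perfect valuation ring of characteristic $p$, with fraction field
$\bbC_p^\flat$. Let $\varphi$ be the Frobenius automorphism of
$\Ainf=W(\cO^\flat)$. Our roots of unity define an element
$\varepsilon\in\cO^\flat$. Put
$$\varpi=[\varepsilon]-1,\qquad \xi=\varphi(\varpi)/\varpi.$$
(These are $\mu$ and $\tilde\xi$ in \cite{BMS}.) The element $\varpi$ is a
uniformizer of $\Bdr^+$. In $\cO^\flat=\Ainf/p$ we have $\xi=\varpi^{p-1}$, and
$\varpi^s\in\bbC_p^\flat=\cO^\flat[1/\varpi]$ is defined for all
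$s\in\bbZ[1/p]$.

Let $Z$ be a power of $X$, and let $\fZ$ be the formal model of $Z$ over $\cO$
given by \ref{prime}(i). Bhatt, Morrow and Scholze construct a bounded complex
$A\Omega$ of Zariski sheaves of $\Ainf$-modules on $\fZ$, equipped with a
product. It is obtained by applying the d\'ecalage functor $L\eta_\varpi$ to
the derived direct image of the period sheaf $\bbA_{\mathrm{inf}}$ of the
generic fibre. Quotients such as $A\Omega/p$ are taken in the derived sense.
We use the following facts.

\medskip

\noindent A. The $j$-th cohomology sheaf of $A\Omega/\xi$ is isomorphic to
$\Omega^j_{\fZ/\cO}$. Frobenius induces a semilinear isomorphism
$A\Omega\simeq L\eta_\xi A\Omega$ \cite[\S\S8--9]{BMS}.

\medskip

\noindent B. The map $\bbZ_p\to\bbA_{\mathrm{inf}}$ induces a
$\varphi$-equivariant isomorphism
$$R\Gamma(Z,\bbZ_p)\otimes\Ainf[1/\varpi]\simeq R\Gamma(\fZ,A\Omega)[1/\varpi].$$
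The complex $R\Gamma(\fZ,A\Omega)$ is perfect and specializes to de Rham
cohomology \cite[Theorem 14.3]{BMS}. In particular, it satisfies the K\"unneth
formula.

\medskip

\noindent C. Since crystalline cohomology is torsion-free,
$\mathsf M^i(Z)=H^i(\fZ,A\Omega)$ is a finite free Breuil--Kisin--Fargues
module. By Fargues' theorem, such modules are equivalent to pairs $(T,\Xi)$,
where $T$ is a finite free $\bbZ_p$-module and $\Xi$ is a $\Bdr^+$-lattice in
$T\otimes\Bdr$. The module $\mathsf M^i(Z)$ corresponds to
$$T=H^i(Z,\bbZ_p),\qquad \Xi=D_{\mathrm{dR}}(T[1/p])\otimes\Bdr^+$$
\cite[Theorems 4.28, 13.1, 14.5]{BMS}. Considering morphisms from the rank one
module $\varpi^n\Ainf$, we find that for $z\in T$
$$\varpi^nz\in\mathsf M^i(Z)\iff\varpi^nz\in\Xi.$$
In the top degree $i=2\dim Z$ we have
$\mathsf M^i(Z)=T\otimes\varpi^{\dim Z}\Ainf$.

\medskip

\noindent D. The module $\mathsf M^w(X)$ is a base change of the Breuil--Kisin
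module of $H^w(X,\bbZ_p)$, under a map which takes the Eisenstein polynomial to
a generator of $(\xi)$ \cite[Proposition 4.34]{BMS}. For $p>2$ and a lattice in
a crystalline representation over an unramified field with weights in $[0,p]$,
the matrix of Frobenius on the Breuil--Kisin module is equivalent to a diagonal
matrix. The diagonal entries are the powers of the Eisenstein polynomial given
by the weights \cite[Theorem 4.1]{GLS}. Hence
$$\mathsf M^w(X)/\varphi(\mathsf M^w(X))\simeq
\bigoplus_a(\Ainf/\xi^a)^{h^{a,w-a}(X)}.$$

\medskip

If $C$ permutes $p$ of the factors of $Z$, the construction of $A\Omega$ can be
carried out with $C$-equivariant sheaves, and it commutes with forgetting the
action. Its equivariant cohomology is computed by
$R\Gamma(C,R\Gamma(\fZ,A\Omega))$. The comparison in B therefore holds
equivariantly.

\begin{defn}
Let $\Lambda^i(Z)\subset H^i(Z,\bbF_p)\otimes\bbC_p^\flat$ be the image of
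$H^i(\fZ,A\Omega/p)$. The {\it height} and the {\it excess} of
$z\in H^i(Z,\bbF_p)$ are
$$\hgt(z)=\inf\{s\in\bbZ[1/p]\mid\varpi^sz\in\Lambda^i(Z)\},\qquad
\delta(z)=\hgt(z)-i/2.$$
For equivariant classes we define $\Lambda^i_C(Z)$, $\hgt$ and $\delta$ in the
same way. The height and excess of a $p$-adic class are those of its reduction.
\end{defn}

By \ref{bms}.C, $\Lambda^i(Z)=\mathsf M^i(Z)/p$ is free. The excess of a sum of
classes of the same degree is at most the largest excess of a summand. We now
prove two upper bounds and two lower bounds.

\begin{lemma}\label{small}
Let $z\in H^i(X^m,\bbZ_p)$. Suppose that $pz$ is a sum of images of classes on
$X$ under admissible correspondences. Then $\delta(z)\leq d/2$.
\end{lemma}

\begin{pf}
The Hodge types $(a,w-a)$ of $H^w(X)$ satisfy $a\leq(w+d)/2$. By the filtered
de Rham comparison, $\varpi^{\lfloor(w+d)/2\rfloor}H^w(X,\bbQ_p)$ lies in the
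lattice $\Xi$ of $H^w(X)$. An admissible map
$H^w(X,\bbQ_p)\to H^{w+2j}(X^m,\bbQ_p(j))$ is Galois equivariant over a finite
extension of $\bbQ_p$. Once the twist is trivialized, it therefore takes $\Xi$
into $\varpi^{-j}\Xi$. As $p$ is invertible in $\Bdr^+$, we get
$\varpi^{\lfloor(i+d)/2\rfloor}z\in\Xi$. By \ref{bms}.C this element lies in
$\mathsf M^i(X^m)$, and we reduce modulo $p$.
\end{pf}

Let $\gamma$ be a $C$-invariant cycle of codimension $n$ on $Z$, with support
$\Sigma$. By purity $H^{2n}_{C,\Sigma}(Z)=H^{2n}_\Sigma(Z)^C$, so $\gamma$ has
an equivariant class supported on $\Sigma$.

\begin{prop}\label{cycles}
Let $C$ act on $Z=X^m\times X^p$ through the second factor. Let $\gamma$ be a
$C$-invariant algebraic cycle of codimension $n$ on $Z$. Then its class
$c\in H^{2n}_C(Z,\bbF_p)$ has height at most $n$. The induced map
$$\gamma_*:H^*(X^m,\bbF_p)\to H^*_C(X^p,\bbF_p)$$
does not increase the excess.
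\end{prop}

\begin{pf}
Let $\Sigma_0$ be the special fibre of the closure of the support $\Sigma$. It
has codimension $n$ in the special fibre of $\fZ$. Let
$I\subset\Lambda^{2n}_C(Z)$ be the image of
$H^{2n}_{C,\Sigma_0}(\fZ,A\Omega/p)$.

\medskip

\noindent{\it Claim.} $\varpi^{(p-1)n}I\subset\varphi(I)$.

\medskip

Assume the claim. The rigid generic fibre of $\fZ-\Sigma_0$ does not meet
$\Sigma$, so $c$ vanishes in its equivariant \'etale cohomology. After
inverting $\varpi$, the complex $A\Omega/p$ is the derived direct image of
$\bbA_{\mathrm{inf}}/p$. Hence $c$ maps to zero in
$H^{2n}_C(\fZ-\Sigma_0,A\Omega/p)[1/\varpi]$. This means that $\varpi^sc\in I$
for some $s$. Since $\varphi$ is bijective and fixes $c$, the claim allows us
to replace $s$ by $(s+(p-1)n)/p$. The iterates of this substitution converge to
$n$. Thus $\hgt(c)\leq n$.

The cohomology modules of $X^m$ are free, so the K\"unneth formula gives
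$\Lambda^*_C(Z)=\Lambda^*(X^m)\otimes\Lambda^*_C(X^p)$. The lattice
$\Lambda^*(X^m)$ is closed under products, and by \ref{bms}.C integration maps
it to $\varpi^{md}\cO^\flat$. Therefore
$$\hgt(\gamma_*z)\leq\hgt(z)+n-md.$$
As $\gamma_*$ raises degrees by $2(n-md)$, this is the second assertion.

It remains to prove the claim. Represent $A\Omega$ by a complex $K$ of
$\xi$-torsion-free equivariant sheaves. Then $L\eta_\xi A\Omega$ is the complex
$\eta K\subset K[1/\xi]$ with terms
$$(\eta K)^j=\{x\in\xi^jK^j\mid dx\in\xi^{j+1}K^{j+1}\}.$$
Put $K_j=\eta K\cap\xi^jK$. The definition gives
$K_j/K_{j+1}\simeq\tau_{\leq j}(K/\xi)$. Hence the inclusion
$\xi^{j+1}K/K_{j+1}\to\xi^jK/K_j$ has cokernel quasi-isomorphic to
$\tau_{>j}(K/\xi)$. Both $K$ and $\eta K$ have bounded cohomology, so
$\xi^jK/K_j$ is acyclic for large $j$. By \ref{bms}.A, the complex
$D=\xi^nK/K_n$ is thus a finite iterated extension of the complexes
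$\Omega^j_{\fZ/\cO}[-j]$ with $j>n$.

Our model is defined over $\bbZ_p$, and $\cO/p$ is an
$\overline{\bbF}_p$-algebra. So $\Omega^j_{\fZ/\cO}/p$ is a direct sum of copies
of a vector bundle on the smooth special fibre. Its cohomology with supports in
$\Sigma_0$ vanishes in degrees less than $n$, and so does its equivariant
cohomology with these supports. It follows that $H^{2n}_{C,\Sigma_0}(D/p)=0$.
Therefore the map
$$H^{2n}_{C,\Sigma_0}(K_n/p)\to H^{2n}_{C,\Sigma_0}(\xi^nK/p)$$
is surjective. Map both sides to $H^{2n}_C(Z,\bbF_p)\otimes\bbC_p^\flat$. The
image of the right side is $\varpi^{(p-1)n}I$. The map from the left side
factors through $H^{2n}_{C,\Sigma_0}(\eta K/p)$, whose image is $\varphi(I)$ by
\ref{bms}.A.
\end{pf}

\begin{lemma}\label{large}
If $h^{a,w-a}(X)\neq 0$, then some $x\in H^w(X,\bbZ_p)$ satisfies
$p\hgt(x)\geq(p-1)a$.
\end{lemma}

\begin{pf}
Put $\Lambda=\Lambda^w(X)$ and $\Lambda_0=H^w(X,\bbF_p)\otimes\cO^\flat$. In a
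basis of $H^w(X,\bbF_p)$, Frobenius raises coordinates to the $p$-th power.
Since $\Lambda$ is bounded and stable under $\varphi$, it lies in $\Lambda_0$.
Let $s\in\bbZ[1/p]$ exceed the heights of all elements of the finite set
$H^w(X,\bbF_p)$. Then $\varpi^s\Lambda_0\subset\Lambda$, and so
$$\varpi^{ps}\Lambda\subset\varpi^{ps}\Lambda_0
=\varphi(\varpi^s\Lambda_0)\subset\varphi(\Lambda).$$
By \ref{bms}.D, $\Lambda/\varphi(\Lambda)$ has a summand
$\cO^\flat/\varpi^{(p-1)a}$. Hence $ps\geq(p-1)a$. Finally, every mod $p$ class
on $X$ lifts to a $p$-adic class.
\end{pf}

\subsection{External powers}\label{power}
We recall Steenrod's construction \cite[Ch.~VII--VIII]{SE}. For
$G\subset S_p$, the $G$-equivariant cohomology of $X^p$ is the hypercohomology
of $G$ with coefficients in the $p$-th tensor power of the cochain complex of
$X$. In particular, the spectral sequence
\begin{equation}\label{ss}
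H^r(C,H^s(X^p,\bbF_p))\Longrightarrow H^{r+s}_C(X^p,\bbF_p)
\end{equation}
degenerates at $E_2$. A class $x\in H^w(X,\bbZ_p)$ has an external power
$P(x)\in H^{pw}_C(X^p,\bbZ_p)$. It restricts to $x^{\otimes p}$ on $X^p$, and
$\Gamma$ acts on it by the $w$-th power of the sign character.

A generator of $\Gamma=\bbF_p^\times$ is represented by a $(p-1)$-cycle, so the
sign is the quadratic character of $\Gamma$. If $\lambda$ generates
$H^2(C,\bbZ_p)=\bbF_p$, then $\Gamma$ acts on $\lambda^{(p-1)/2}$ by the same
character. For odd $w$ we thus get a $\Gamma$-invariant class
$$\theta(x)=\lambda^{(p-1)/2}P(x)\in H^{pw+p-1}_C(X^p,\bbZ_p),$$
which is killed by $p$.

\begin{lemma}\label{frobenius}
For $x$ of odd degree, $\hgt(\theta(x))\geq p\hgt(x)$.
\end{lemma}

\begin{pf}
Choose a homogeneous basis $\{e_j\}$ of $\Lambda^*(X)$. Since $p$ is odd, the
$\cO^\flat[C]$-module $\Lambda^*(X^p)=\Lambda^*(X)^{\otimes p}$ is the sum of a
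free module and a trivial module with basis $\{e_j^{\otimes p}\}$. Consider the
spectral sequence with $E_2^{r,s}=H^r(C,\Lambda^s(X^p))$ which computes the
equivariant cohomology of $A\Omega/p$. Its $E_2$-terms are free over
$\cO^\flat$. On inverting $\varpi$ it becomes (\ref{ss}) tensored with
$\bbC_p^\flat$. So it degenerates too, and the filtration which (\ref{ss})
induces on $\Lambda^*_C(X^p)$ has the groups $E_2^{r,s}$ as its graded pieces.

Write the reduction of $x$ as $\sum c_je_j$ with $c_j\in\bbC_p^\flat$. The
class $\theta(x)$ has filtration $p-1$, and its leading term is the class of
$x^{\otimes p}$ modulo norms. This is $\sum c_j^pe_j^{\otimes p}$. If
$\varpi^s\theta(x)\in\Lambda^*_C(X^p)$, then $\varpi^sc_j^p\in\cO^\flat$ for
all $j$. Hence $\varpi^{s/p}x\in\Lambda^*(X)$.
\end{pf}

\section{Irrationality of the zeta-function}

\noindent{\it Proof of Theorem \ref{main}.}
The hypothesis implies that $d=\dim X\geq 2$. Assume that $B\,\zeta(X,t)=A$ with
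$A,B\in\hK[t]$ and $B(0)=1$. Choose $p>\deg A+\deg B+b(X)$ as in \ref{prime}.
Then (\ref{factoreq}) holds. By Hodge symmetry and Serre duality we may suppose
that $a-b\geq 2$ and $w=a+b\leq d$.

Lemma \ref{exceptional}(iii) extends the restriction to $U$ of any equivariant
class to $Y$. If the class is $\Gamma$-invariant, we can average and make the
extension $\Gamma$-invariant too.

\medskip

\noindent{\it Case 1: $w$ is even.} By \ref{prime}(ii) and Poincar\'e duality
there are classes $x,x'\in H^*(X,\bbZ_p)$, of types $(a,b)$ and $(d-a,d-b)$,
with $\int_Xxx'=1$. Let $y,y'\in H^*(Y,\bbZ_p)^\Gamma$ extend $P(x)|_U$ and
$P(x')|_U$. The correspondences in (\ref{factoreq}) respect the Hodge
decomposition. So by \ref{prime}(ii) all Hodge components of $y$ and $y'$ lie
in the image of $H^*(Y,\bbZ_p)$.

Let $\bar x,\bar x'\in H^*(S,\bbC)=H^*(X^p,\bbC)^C$ be the classes given by
$x^{\otimes p}$ and $x'^{\otimes p}$. The difference $y-\rho^*\bar x$ vanishes
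on $U$. By Lemma \ref{exceptional}(ii) it involves only types $(r,s)$ with
$|r-s|\leq d$. But $\rho^*\bar x$ has type $(pa,pb)$, and $pa-pb>d$. Therefore
$\rho^*\bar x$ is a Hodge component of $y$. Likewise $\rho^*\bar x'$ is a Hodge
component of $y'$. Their intersection number must then lie in $\bbZ_p$.
However,
$$\int_Y\rho^*\bar x\cdot\rho^*\bar x'
=\frac1p\int_{X^p}(xx')^{\otimes p}=\frac1p.$$

\medskip

\noindent{\it Case 2: $w$ is odd.} Now $a\geq(w+3)/2$ and $d\geq 3$. Take $x$
as in Lemma \ref{large} and put $i=pw+p-1$. Lemma \ref{frobenius} gives
\begin{equation}\label{lower}
\delta(\theta(x))\geq(p-1)\frac{w+3}{2}-\frac i2=p-1-\frac w2>\frac d2,
\end{equation}
since $w\leq d<p-1$.

Let $y\in H^i(Y,\bbZ_p)^\Gamma$ extend $\theta(x)|_U$. Then $py$ vanishes on
$U$. By Lemma \ref{exceptional}(ii), each class $z_r=\alpha_r(y)$ satisfies the
hypothesis of Lemma \ref{small}. Thus $\delta(z_r)\leq d/2$.

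Restrict the cycle $\beta_r$ to $X^{m_r}\times U$, pull it back to
$X^{m_r}\times(X^p-\Delta)$, and take its closure. The result is a
$C$-invariant cycle $\gamma_r$ on $X^{m_r}\times X^p$. By (\ref{factoreq}),
$$\sum_r(\gamma_r)_*(z_r)|_U=\sum_r\beta_r(z_r)|_U=y|_U=\theta(x)|_U.$$
The diagonal has codimension $d(p-1)$, and $i\leq p(d+1)-1<2d(p-1)$. So the
restriction $H^i_C(X^p,\bbF_p)\to H^i(U,\bbF_p)$ is injective. It follows that
$\theta(x)=\sum_r(\gamma_r)_*(z_r)$ modulo $p$. Proposition \ref{cycles} now
gives $\delta(\theta(x))\leq d/2$, contrary to (\ref{lower}). \qed

\section{A measure with values in a field}

\subsection{The measure $\mu:\hK\to\cH$}
Using an isomorphism $\bbC\simeq\overline{\bbQ}_2$, choose a valuation
$\val:\bbC^\times\to\bbQ$ with $\val(2)=1$. Let $O$ be its valuation ring. For
$Z$ smooth and projective, let $H^i_O$ be the $O$-span of the integral classes
in $H^i(Z,\bbC)$. For $a+b=i$, define two $O$-lattices in $H^{a,b}(Z)$ as the
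projections
$$L_+^{a,b}=\operatorname{pr}^{a,b}\Bigl(H^i_O\cap\bigoplus_{r\geq a}H^{r,i-r}\Bigr),
\qquad
L_-^{a,b}=\operatorname{pr}^{a,b}\Bigl(H^i_O\cap\bigoplus_{r\leq a}H^{r,i-r}\Bigr).$$
These are the graded pieces of two saturated filtrations of $H^i_O$. Such
filtrations split over a valuation ring. Hence the lattices are finite free,
and their formation commutes with direct sums and tensor products of integral
Hodge structures.

By the theory of elementary divisors there are a basis $\{e_j\}$ of
$L_-^{a,b}$ and scalars $c_j^{a,b}$ such that $\{c_j^{a,b}e_j\}$ is a basis of
$L_+^{a,b}$. The valuations of the scalars are uniquely determined. Put
$$\mu(Z)=\sum_{a,b,j}u^av^bz^{\val(c_j^{a,b})}\in\bbZ[z^\bbQ][u,v].$$
The K\"unneth formula shows that $\mu$ is multiplicative. The blowup and
projective bundle formulas for integral Hodge structures show that it respects
the blowup relations. By Bittner's theorem \cite{Bi}, these relations among
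smooth projective varieties present $K_0[\cV_\bbC]$. So $\mu$ is a motivic
measure, and $\mu(\bbL)=uv$. The degree of $\mu(Z)$ in $u$ is at most $\dim Z$
for every variety $Z$. Therefore $\mu$ extends to a homomorphism
$$\mu:\hK\to\cH=\bbQ(z^\bbQ,v)((u^{-1})).$$

From now on $X$ is a smooth connected projective surface with
$g=h^{2,0}(X)\geq 1$. Write $c_j=c_j^{2,0}$, and let $e_1,\dots,e_g$ be the
corresponding basis of $L_-^{2,0}$.

\begin{lemma}\label{top}
The coefficient of $u^{2n}v^0$ in $\mu(X^{(n)})$ is
$$\sum_{k_1+\dots+k_g=n}\ \prod_{j=1}^g z^{\val(k_j!)+k_j\val(c_j)}.$$
\end{lemma}

\noindent{\it Proof of Theorem \ref{field}.}
Assume the lemma, and suppose that $\zeta_\mu(X,t)$ is rational. A series
$\sum a_nt^n$ over a field is rational if and only if, for some $m$, the Hankel
determinants $\det(a_{n+i+j})_{0\leq i,j\leq m}$ vanish for all large $n$. This
condition survives any specialization of the coefficients to a field.

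The coefficients of $\zeta_\mu(X,u^{-2}t)$ lie in $\bbZ[z^\bbQ][u^{-1},v]$.
Specialize them by $u^{-1}\mapsto 0$, $v\mapsto 0$ and $z^s\mapsto 2^{-s}$. By
the lemma, the complex power series
$$\Phi(t)=\prod_{j=1}^gf(2^{-\val(c_j)}t),\qquad
f(t)=\sum_{k\geq 0}2^{-\val(k!)}t^k,$$
is rational. Since $k-\val(k!)$ is the sum of the binary digits of $k$,
$$f(t)=\prod_{r\geq 0}\bigl(1+2(t/2)^{2^r}\bigr).$$
This function is holomorphic in the disc $|t|<2$ and has infinitely many zeros
there. So $\Phi$ has infinitely many zeros in the smallest of the discs of
convergence of its factors. As $\Phi(0)=1$, it is not rational. \qed

\medskip

\noindent{\it Proof of the lemma.}
The coefficient in question is unchanged if we add classes of dimension less
than $2n$. So we may replace $X^{(n)}$ by the Hilbert scheme $X^{[n]}$, which is
smooth and projective. Pullback along the rational map
$X^n\dashrightarrow X^{[n]}$ identifies $H^{2n,0}(X^{[n]})$ with
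$(H^{2,0}(X)^{\otimes n})^{S_n}$; see \cite[\S3]{LL1}. We first show that
\begin{equation}\label{divided}
L_-^{2n,0}(X^{[n]})=(L_-^{2,0}(X)^{\otimes n})^{S_n}.
\end{equation}
The left side is the projection of the whole lattice $H^{2n}_O$. Pullback is
given by an integral correspondence, which proves the inclusion $\subset$.

For the other inclusion, let $x\in H^2(X,\bbZ)$ be the first Chern class of a
topological line bundle $\cL$. The structure sheaf of the universal subscheme
of $X\times X^{[k]}$ transforms $\cL$ into a class $\cL^{[k]}$ in the
topological $K$-theory of $X^{[k]}$. On the open set of distinct points in
$X^k$, this class pulls back to $\bigoplus_i\operatorname{pr}_i^*\cL$. So
$c_k(\cL^{[k]})$ pulls back there to $x^{\otimes k}$. A class on $X^k$ which
vanishes on a dense Zariski open set has no component of type $(2k,0)$ or
$(0,2k)$. Therefore $(x^{2,0})^{\otimes k}\in L_-^{2k,0}(X^{[k]})$.

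Now let $x_1,\dots,x_m$ be a basis of $H^2(X,\bbZ)$ modulo torsion, and let
$k_1+\dots+k_m=n$. Push forward along the rational map
$\prod X^{[k_i]}\dashrightarrow X^{[n]}$. On forms of top degree this is the
trace. It follows that the left side of (\ref{divided}) contains the projection
of the sum over the $S_n$-orbit of
$x_1^{\otimes k_1}\otimes\cdots\otimes x_m^{\otimes k_m}$. These orbit sums form
a basis of $((H^2_O)^{\otimes n})^{S_n}$. Since $H^2_O\to L_-^{2,0}(X)$ is a
split surjection, (\ref{divided}) follows. The same proof gives
$$L_+^{0,2n}(X^{[n]})=(L_+^{0,2}(X)^{\otimes n})^{S_n}.$$

By Poincar\'e duality, $L_+^{2n,0}=H^{2n}_O\cap H^{2n,0}$ is the lattice dual to
$L_+^{0,2n}$. In particular, the basis $\{e_j'\}$ dual to $\{c_je_j\}$ is a
basis of $L_+^{0,2}(X)$. For $k=(k_1,\dots,k_g)$ with $\sum k_j=n$, let
$\sigma_k$ and $\sigma'_k$ be the orbit sums of $\bigotimes e_j^{\otimes k_j}$
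and $\bigotimes e_j'^{\otimes k_j}$. They form bases of $L_-^{2n,0}$ and
$L_+^{0,2n}$. The pairing of $\sigma_k$ with $\sigma'_l$ vanishes for
$k\neq l$, and
$$\int_{X^{[n]}}\sigma_k\sigma_k'=\frac1{n!}\int_{X^n}\sigma_k\sigma'_k
=\prod_j\frac{1}{k_j!\,c_j^{k_j}}.$$
Hence the vectors $\bigl(\prod_jk_j!\,c_j^{k_j}\bigr)\sigma_k$ form a basis of
$L_+^{2n,0}(X^{[n]})$, which gives the stated formula. \qed

\begin{thebibliography}{FKW}

\bibitem[An]{An} Y.~Andr\'e, {\it Pour une th\'eorie inconditionnelle des
motifs}, Publ. Math. IH\'ES {\bf 83} (1996).

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, {\it Integral $p$-adic Hodge
theory}, Publ. Math. IH\'ES {\bf 128} (2018).

\bibitem[Bi]{Bi} F.~Bittner, {\it The universal Euler characteristic for
varieties of characteristic zero}, Compos. Math. {\bf 140} (2004).

\bibitem[BE]{BE} S.~Bloch, H.~Esnault, {\it The coniveau filtration and
non-divisibility for algebraic cycles}, Math. Ann. {\bf 304} (1996).

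\bibitem[Bo]{Bo} M.~Bondarko, {\it Weight structures vs.\ $t$-structures; weight
filtrations, spectral sequences, and complexes (for motives and in general)},
J. K-Theory {\bf 6} (2010).

\bibitem[Bu]{Bu} A.~Burke, {\it Involution on the graded Grothendieck ring of
varieties and $\mathbb D$-singularities}, arXiv:2508.17587.

\bibitem[Ca]{Ca} J.~W.~S.~Cassels, {\it An embedding theorem for fields}, Bull.
Austral. Math. Soc. {\bf 14} (1976).

\bibitem[DL]{DL} J.~Denef, F.~Loeser, {\it On some rational generating series
occurring in arithmetic geometry}, in: Geometric aspects of Dwork theory, de
Gruyter, 2004.

\bibitem[Ef]{Ef} A.~Efimov, {\it Some remarks on L-equivalence of algebraic
varieties}, Selecta Math. {\bf 24} (2018).

\bibitem[Ek]{Ek} T.~Ekedahl, {\it The Grothendieck group of algebraic stacks},
arXiv:0903.3143.

\bibitem[Er]{Er} A.~V.~Ershov, {\it Higher Brauer invariants and birational
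geometry}, arXiv:2612.44275.

\bibitem[FKW]{FKW} B.~Farb, M.~Kisin, J.~Wolfson, {\it Essential dimension via
prismatic cohomology}, Duke Math. J. {\bf 173} (2024).

\bibitem[GLS]{GLS} T.~Gee, T.~Liu, D.~Savitt, {\it The Buzzard--Diamond--Jarvis
conjecture for unitary groups}, J. Amer. Math. Soc. {\bf 27} (2014).

\bibitem[Ka]{Ka} M.~Kapranov, {\it The elliptic curve in the S-duality theory
and Eisenstein series for Kac--Moody groups}, arXiv:math/0001005.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Lectures on resolution of singularities},
Ann. of Math. Studies {\bf 166}, Princeton, 2007.

\bibitem[LL1]{LL1} M.~Larsen, V.~A.~Lunts, {\it Motivic measures and stable
birational geometry}, Mosc. Math. J. {\bf 3} (2003).

\bibitem[LL2]{LL2} M.~Larsen, V.~A.~Lunts, {\it Rationality criteria for motivic
zeta functions}, Compos. Math. {\bf 140} (2004).

\bibitem[LL3]{LL3} M.~Larsen, V.~A.~Lunts, {\it Irrationality of motivic zeta
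functions}, Duke Math. J. {\bf 169} (2020).

\bibitem[Sh]{Sh} V.~Shein, {\it Singularities of symmetric powers and
irrationality of motivic zeta functions}, arXiv:2508.15065.

\bibitem[SE]{SE} N.~Steenrod, D.~Epstein, {\it Cohomology operations}, Ann. of
Math. Studies {\bf 50}, Princeton, 1962.

\bibitem[SV]{SV} A.~Suslin, V.~Voevodsky, {\it Singular homology of abstract
algebraic varieties}, Invent. Math. {\bf 123} (1996).

\bibitem[Vo]{Vo} V.~Voevodsky, {\it Triangulated categories of motives over a
field}, in: Cycles, transfers, and motivic homology theories, Ann. of Math.
Studies {\bf 143}, Princeton, 2000.

\end{thebibliography}

\end{document}
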